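\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\def\R{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\cal E}}
\newcommand{\D}{{\cal D}}
\newcommand{\M}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cR}{{\cal R}}
\newcommand{\pf}{\noindent{\bf Proof\,:} }
\newcommand{\epf}{{\hfill$\Box$}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Minimizers of the particle number-Casimir functional for the
Einstein-Vlasov system: sharp existence and nonlinear stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Andr\'easson and Kunze posed the problem of minimizing the particle
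number-Casimir functional with exponent $k$ at fixed mass and under a bound on
the energy density. Minimizers are known to exist for $k<3/2$, and to be static
solutions if a smallness condition holds. We settle the existence question for
all $k>0$ and all density bounds. A minimizer exists exactly when the mass is
at least a threshold. This threshold is positive if and only if $k\ge 3/2$, and
in that case no minimizer is static. We then prove that every static minimizer
is nonlinearly stable: nearby spherically symmetric data launch global, future
geodesically complete solutions of the Einstein-Vlasov system that stay nearby.
The same holds for all isotropic polytropes with $0<k<7/2$ before the first
critical point of the fractional binding energy. The main new tool is a bound
on the particle momenta that is uniform in time and needs only $L^1$-closeness
to a static solution without photon spheres.
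\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

A self-gravitating collisionless gas in General Relativity is described by the
Einstein-Vlasov system; see \cite{A} for a review. We work in spherical
symmetry, with the metric $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\Omega^2$. For
$x,v\in\R^3$ put $r=|x|$, $w=x\cdot v/r$, $\ell=|x\wedge v|$ and
$\E=\sqrt{1+|v|^2}$. The equations for the density $f=f(t,x,v)\ge 0$ are
\begin{gather}
 \partial_t f+e^{\mu-\lambda}\frac{v}{\E}\cdot\nabla_x f
 -(\lambda_t w+e^{\mu-\lambda}\mu_r\E)\,\frac{x}{r}\cdot\nabla_v f=0,
 \label{vlasov}\\
 e^{-2\lambda}=1-\frac{2m}{r},\qquad
 \mu_r=e^{2\lambda}\Big(\frac{m}{r^2}+4\pi rp\Big),\qquad
 \lambda_t=-4\pi re^{\lambda+\mu}j,\label{field}
\end{gather}
where $\mu(t,\infty)=0$, $m=\int_{|x|\le r}\rho\,dx$ and
\[ (\rho,j,p,q)=\int_{\R^3}\Big(\E,\,w,\,\frac{w^2}{\E},\,
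   \frac{|v|^2-w^2}{\E}\Big)f\,dv. \]
Let $k>0$ and $\chi(s)=\frac{k}{k+1}s^{1+1/k}$. The mass, the particle number
and the particle number-Casimir functional,
\[ \M(f)=\iint\E f,\qquad \cN(f)=\iint e^\lambda f,\qquad
   \D(f)=\iint e^\lambda(\chi(f)-f), \]
are conserved. Here and below $\iint$ is the integral over $\R^3\times\R^3$
with respect to $dx\,dv$, and all densities are spherically symmetric.

For the Vlasov-Poisson system, Guo and Rein \cite{GR} obtained stable steady
states by minimizing a conserved functional. Wolansky \cite{Wol} proposed $\D$
for the same purpose in the relativistic case, but his argument has gaps
\cite{AK0}. Andr\'easson and Kunze \cite{AK} formulated the problem
\[ I=\inf_{f\in{\cal A}}\D(f),\qquad
   {\cal A}=\{f\ge 0:\ \M(f)=M,\ \rho_f\le\sigma\}. \]
We consider it for all $\sigma>0$ and
\[ 0<M<M_\sigma:=\Big(\frac{3}{32\pi\sigma}\Big)^{1/2}. \]
This is the full range in which $2m/r<1$ on ${\cal A}$. Indeed,
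$m\le\min\{\frac{4\pi}{3}\sigma r^3,M\}$ gives
$2m/r\le(M/M_\sigma)^{2/3}$, and the homogeneous ball attains this bound. The
inequality $I<-M$ is called the Casimir-binding-energy condition (CBEC).

The main result of \cite{AK}, Theorem 2.2 there, states that for $k\le 2$ and
$\sigma\le 1$ the condition (CBEC) holds and a compactly supported minimizer
exists. Andr\'easson and Martinson \cite{AM} found an error in the verification
of (CBEC) and repaired it for $k<3/2$. For these $k$ they also showed that the
minimizer is a static solution if the bound on $m/r$ is small enough. Our first
theorem treats all $k$, $\sigma$ and $M$. It shows in particular that for
$3/2\le k\le 2$ the statement of \cite{AK} is true above a positive mass
threshold and false below it.

The purpose of the variational problem is stability, and it is conjectured in
\cite{AK} that a static solution $(1-Ce^{\mu}\E)_+^k$ with $\D<-\M$ is stable
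under mass-preserving perturbations. The linearized problem is well understood
through the work of Ipser and Thorne \cite{IT,Ip}, of Had\v{z}i\'c, Lin and
Rein \cite{HR,HLR}, and recently of Lin and Wang \cite{LW}, who prove linear
stability of polytropes up to and beyond the first maximum of the fractional
binding energy. Nonlinear stability is listed as open in \cite{AM}, and we know
of no regular static solution with matter for which it has been proved. There
are two obstructions. The evolution does not respect the constraint
$\rho\le\sigma$, and the conserved quantities do not prevent a very small
amount of matter from concentrating at the centre. Thus even global existence
near a static solution was unknown. Our second theorem overcomes both
obstructions. It yields nonlinear stability of all static minimizers, and of
many static solutions that are not minimizers.

The results are stated in Section \ref{main_sect}. Sections
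\ref{red_sect}--\ref{ex_sect} solve the variational problem. Sections
\ref{coer_sect} and \ref{mom_sect} contain the two estimates behind stability,
and their hypothesis is verified in Section \ref{which_sect}. Two lemmas on
static solutions are postponed to Section \ref{tech_sect}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Main results and outline of the proofs}
\label{main_sect}

For every $\kappa\in\,]0,1[$ there is a unique static solution of the form
\[ f_\kappa=(1-y(r)\E)_+^k,\qquad y'=\mu' y,\qquad y(0)=1-\kappa, \]
see \cite{RaR}. If $k\le1$, then (\ref{vlasov}) is understood to mean that
$f_\kappa$ is constant along characteristics. We call $f_\kappa$ a
{\em polytrope} if it has compact support, i.e., if $y(R)=1$ for some
$R<\infty$. In this case $y=Ce^\mu$ with $C=(1-2\M(f_\kappa)/R)^{-1/2}>1$.

\begin{theorem}\label{thmA}
Let $k,\sigma>0$. There is $M_c\in[0,M_\sigma]$ such that the following holds
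for $M\in\,]0,M_\sigma[$.
\begin{itemize}
\item[(a)] (CBEC) holds if and only if $M>M_c$, and a minimizer exists if and
only if $M\ge M_c$. Every minimizer is continuous, isotropic, bounded by $1$
and compactly supported. There are at most countably many $M$ with more than
one minimizer.
\item[(b)] If $k<3/2$, then $M_c=0$. There is $M_s\in\,]0,M_\sigma]$ such that
every minimizer is a polytrope if $M<M_s$, and no minimizer is static if
$M>M_s$.
\item[(c)] If $k\ge 3/2$, then $M_c>0$, every polytrope has $\D>-\M$, and no
minimizer is static. We have $M_c<M_\sigma$ if $\sigma$ is small enough, and
also whenever $k\le 2$ and $\sigma\le 1$.
\end{itemize}
\end{theorem}

For the evolution we rely on Rein and Rendall \cite{RR}: every
$0\le\mathring f\in C^1_c(\R^6)$ with $2m/r<1$ launches a unique regular
solution on a maximal interval $[0,T[$, with $f(t)\in C^1_c$, and $T=\infty$
if $|v|$ stays bounded on the support of $f$. We write
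\[ \|g\|=\iint\E\,|g|. \]

\begin{definition}\label{stabdef}
A polytrope $f_0$ is nonlinearly stable if there is $c_0\ge1$, and for every
$A\ge 1$ there are $\delta_A,C_A>0$, with the following property. Let
$\mathring f\in C^1_c(\R^6)$ be spherically symmetric with
\[ 0\le\mathring f\le A,\qquad \E\le A\ \mbox{ on }\ {\rm supp}\,\mathring f,
   \qquad\|\mathring f-f_0\|\le\delta_A. \]
Then the solution with data $\mathring f$ exists for all $t\ge 0$, the
spacetime is future causally geodesically complete, and for all $t\ge 0$
\[ \|f(t)-f_0\|\le C_A\|\mathring f-f_0\|^{1/2},\qquad
   \E\le c_0A\ \mbox{ on }\ {\rm supp}\,f(t). \]
\end{definition}

The perturbations need not preserve the mass or any Casimir functional, and
they need not be small pointwise. The fractional binding energy is
$b(\kappa)=1-\M(f_\kappa)/\cN(f_\kappa)$. Let $]0,\kappa_b[$ be the largest
interval of this form on which $f_\kappa$ is a polytrope and $b'(\kappa)>0$.

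\begin{theorem}\label{thmB}
\begin{itemize}
\item[(a)] Every minimizer that is a static solution is a nonlinearly stable
polytrope.
\item[(b)] If $0<k<7/2$, then $\kappa_b>0$, and $f_\kappa$ is nonlinearly
stable for all $\kappa\in\,]0,\kappa_b[$.
\item[(c)] There is $k_\ast<3/2$ such that for $k>k_\ast$ every polytrope with
$\D<-\M$ is nonlinearly stable.
\end{itemize}
\end{theorem}

Part (b) is a nonlinear form, for polytropes, of the weak binding energy
hypothesis \cite{GSR}. Part (c) is the conjecture of \cite{AK} for $k>k_\ast$.
By Theorem \ref{thmA} it has content exactly if $k<3/2$. For $k\le k_\ast$ we
do not settle the conjecture beyond the cases in (a) and (b), and we prove no
instability result.

Theorem \ref{thmB} comes from a general criterion. Let $f_0=(1-y\E)_+^k$ be a
polytrope, with associated functions $\lambda_0,\mu_0,\rho_0$ etc. Put
$\varpi=k(1-y\E)^{k-1}$ where $f_0>0$, and $\varpi=0$ elsewhere. Let $X$ be the
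Hilbert space of spherically symmetric $g$ that vanish where $\varpi=0$ and
have $\|g\|_X^2=\iint e^{\lambda_0}g^2/\varpi<\infty$. On $X$ we define
\[ Q(g)=\|g\|_X^2-\int_0^\infty V\lambda_g^2\,dr,\qquad
   \lambda_g=e^{2\lambda_0}\frac{m_g}{r},\qquad
   V=e^{\lambda_0}y\,(1+8\pi r^2p_0). \]
This is the energy form of the linear theory \cite{IT,HR}. Let ${\cal F}$ be
the set of all $\Phi=\Phi(s,\ell)\in C^2([0,\infty[^2)$ such that
$\Phi(0,\ell)=0$ and both $\Phi_s$ and $\Phi_{ss}/\chi''(s)$ are bounded. The
characteristic flow preserves $f$, $\ell$ and the measure $e^\lambda dx\,dv$.
Hence $\cC_\Phi(f)=\iint e^\lambda\Phi(f,\ell)$ is conserved. Its derivative at
$f_0$ is
\[ \cC'_\Phi(g)=\iint e^{\lambda_0}
   \big(\Phi_s(f_0,\ell)\,g+\lambda_g\Phi(f_0,\ell)\big). \]
The choice $\Phi=s$ gives $\cN$ and its derivative $\cN'$.

\begin{theorem}\label{thmC}
Let $f_0$ be a polytrope, with any $k$ and $\kappa$. Suppose that
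\begin{equation}\label{S}
 Q(g)>0\quad\mbox{for all $g\in X\setminus\{0\}$ with $\M(g)=0$ and
 $\cC'_\Phi(g)=0$ for all $\Phi\in{\cal F}$.}\tag{S}
\end{equation}
Then $f_0$ is nonlinearly stable.
\end{theorem}

To prove Theorem \ref{thmA} we first minimize in $v$. What remains is a
one-dimensional problem whose integrand is concave in $\rho$ for every $k$, so
that the restriction $k\le2$ of \cite{AK} does not arise.

Theorem \ref{thmC} combines two estimates. The first says that the conserved
quantities control $\|f-f_0\|$ while $\lambda$ is uniformly close to
$\lambda_0$. The second says that the momenta remain bounded while
$\|f-f_0\|$ is small, and this keeps $\lambda$ close to $\lambda_0$. A scheme
of this kind was used by Had\v{z}i\'c and Rein \cite{HR0} for the relativistic
Vlasov-Poisson system. The difficulty here is that the force in (\ref{vlasov})
contains the pointwise values of $p$ and $j$, which are not controlled by
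$\|f-f_0\|$. We remove them by a radial boost of the frame. In the new frame
the characteristic system is uniformly close to the static one. Since
polytropes turn out to have no photon spheres, a fast particle escapes before
its energy can grow by more than a fixed factor.

Throughout, $c$ denotes a positive constant that may change from line to line.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Reduction to the energy density}
\label{red_sect}

The minimization in $v$ goes back to \cite{Wol,AK1}. Put $\nu=k+\frac32$. For
$y>0$ let $\psi_y=(1-y\E)_+^k$ and
\[ G(y)=\frac{1}{k+1}\int(1-y\E)_+^{k+1}dv,\quad
   \varrho(y)=\int\E\psi_y\,dv,\quad
   P(y)=\int\frac{|v|^2}{3\E}\,\psi_y\,dv. \]
Then $G'=-\varrho$ and $3P\le\varrho$. An integration by parts gives $G=yP$,
so that $-yP'=\varrho+P$. The substitution $\E=1+s(1-y)/y$ yields
\begin{equation}\label{Gam}
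\begin{split}
 G(y)&=(1-y)_+^{\nu+1}\,\Gamma(y),\\
 \Gamma(y)&=\frac{4\pi}{(k+1)y^3}\int_0^1(1-s)^{k+1}(y+s-sy)
 \sqrt{s(2y+s-sy)}\,ds,
\end{split}
\end{equation}
where $\Gamma$ is positive and smooth in $k,y>0$. Thus $G\in C^2$, and
$G''=k\int_{y\E<1}\E^2(1-y\E)^{k-1}dv>0$ on $]0,1[$. The map
$\varrho:\,]0,1]\to[0,\infty[$ is bijective, and we define $n$ by
\[ n(\varrho(y))=y\varrho(y)+G(y),\qquad\mbox{so that}\qquad n'(\varrho(y))=y. \]
The function $n\in C^1([0,\infty[)$ is increasing and strictly concave, with
$n(0)=0$. By (\ref{Gam}),
\begin{equation}\label{nasy}
 c^{-1}s^{1+1/\nu}\le s-n(s)\le c\,s^{1+1/\nu},\qquad s\in[0,\sigma].
\end{equation}
Let $\cR_M$ be the set of radial $\rho$ with $0\le\rho\le\sigma$ and
$\int\rho\,dx=M$, and put
\[ B(\rho)=\int_{\R^3}(e^\lambda n(\rho)-\rho)\,dx,\qquad
   B_\ast(M)=\sup_{\cR_M}B. \]

\begin{lemma}\label{red}
We have $I=-M-B_\ast(M)$. The minimizers of $\D$ are exactly the functions
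$\psi_{n'(\rho(r))}(v)$, where $\rho$ maximizes $B$ on $\cR_M$. Furthermore,
$B_\ast(M)\ge 0$, and $B_\ast(M)>0$ if $k<3/2$.
\end{lemma}
\pf For $s\ge0$ we have $s-\chi(s)\le y\E s+\frac{1}{k+1}(1-y\E)_+^{k+1}$, with
equality if and only if $s=\psi_y$. Take $y=n'(\rho_f(r))$ and integrate in
$v$. This gives $\int(f-\chi(f))\,dv\le n(\rho_f)$, with equality if and only
if $f=\psi_y$ a.e., and the first two claims follow. If $\rho\in\cR_M$ and
$0<\gamma\le1$, then $\gamma^3\rho(\gamma\,\cdot)\in\cR_M$. From
\begin{equation}\label{Bsplit}
 B(\rho)=\int(e^\lambda-1)\rho\,dx-\int e^\lambda(\rho-n(\rho))\,dx,
\end{equation}
$e^\lambda-1\ge m/r$ and (\ref{nasy}) we get
$B(\gamma^3\rho(\gamma\,\cdot))\ge c^{-1}\gamma-c\gamma^{3/\nu}$. This tends to
zero with $\gamma$, and it is positive for small $\gamma$ if $\nu<3$.
\epf

In this notation $f_\kappa$ is determined by $y(0)=1-\kappa$, $m(0)=0$ and
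\begin{equation}\label{ode}
 y'=e^{2\lambda}\Big(\frac{ym}{r^2}+4\pi rG(y)\Big),\qquad
 m'=4\pi r^2\rho,\qquad \rho=-G'(y).
\end{equation}
Upon integration this becomes a Volterra equation for $y$. The usual
contraction argument shows that $y(0)$ determines the solution, and that on
bounded intervals the solution is $C^1$ in $(k,\kappa)$. Since $y'>0$ for
$r>0$, the parameters $(k,\kappa)$ of polytropes form an open set. Using
$\lambda'=e^{2\lambda}(4\pi r\rho-m/r^2)$ and $n(\rho)=y\rho+G$, one checks
that
\begin{align}
 \big(e^\lambda(ym+4\pi r^3G)\big)'&=4\pi r^2e^\lambda(n(\rho)+2G),
 \label{tolman}\\
 \big(r^3e^\lambda G\big)'&=r^2e^\lambda
 \Big(3G-\frac12(e^{2\lambda}-1)\,n(\rho)\Big).\label{virial}
\end{align}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Properties of minimizers}
\label{prop_sect}

Put $y_\sigma=n'(\sigma)$ and $G_\sigma(y)=\max_{0\le s\le\sigma}(n(s)-ys)$ for
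$y\in\R$. The maximum is attained only at
$s=-G_\sigma'(y)=\varrho(\max\{y,y_\sigma\})$, which is Lipschitz in $y$. On
$[y_\sigma,\infty[$ we have $G_\sigma=G$. For $k<3/2$ and $\sigma\le 1$, the
description of minimizers in part (a) below is due to \cite{AM}.

\begin{lemma}\label{struct}
Let $\rho$ maximize $B$ on $\cR_M$.
\begin{itemize}
\item[(a)] There is a strictly increasing $y\in C^1([0,\infty[)$ that solves
(\ref{ode}) with $G_\sigma$ in place of $G$, and $y(\infty)>1$. In particular
$\rho$ is continuous, non-increasing, compactly supported and determined by
$y(0)$.
\item[(b)] The associated minimizer is a polytrope if $y(0)\ge y_\sigma$, and
it is not static if $y(0)<y_\sigma$.
\item[(c)] Let $y_1\in\,]0,1[$ and $\bar M<M_\sigma$. If $y(0)\le y_1$ and
$M\le\bar M$, then $\rho\ge c^{-1}$ on $[0,c^{-1}]$, where $c$ depends only on
$k,\sigma,y_1,\bar M$.
\end{itemize}
\end{lemma}
\pf (a) Let $W(r)=4\pi\int_r^\infty se^{3\lambda}n(\rho)\,ds$. Differentiating
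$B$ along segments in $\cR_M$ and using Fubini's theorem, we obtain
\[ \int(e^\lambda n'(\rho)+W)(\tilde\rho-\rho)\,dx\le 0,\qquad
   \tilde\rho\in\cR_M. \]
Hence there is a constant $C$ such that $e^\lambda n'(\rho)+W\le C$ a.e.\ on
$\{\rho<\sigma\}$ and $e^\lambda n'(\rho)+W\ge C$ a.e.\ on $\{\rho>0\}$.
Otherwise a small transfer of mass from the second set to the first would
violate the inequality. With $y=e^{-\lambda}(C-W)$ these conditions say that
$\rho(r)$ maximizes $n(s)-y(r)s$ on $[0,\sigma]$. Thus $\rho=-G'_\sigma(y)$
a.e., and we use this continuous representative. Now
$y'=-\lambda'y+4\pi re^{2\lambda}n(\rho)$ is the asserted equation.

Where $y>0$ the equation gives $y'\ge ym/r^2$. Where $y\le0$ we have
$\rho=\sigma$ and
$e^{-2\lambda}y'=4\pi rn(\sigma)+|y|(4\pi r\sigma-m/r^2)>0$. So $\rho$ is
non-increasing, whence $m>0$ and $y'>0$ for $r>0$. For large $r$ we have
$0\le G_\sigma(y)\le\rho$, and $r^3\rho\to0$ because $\rho$ is monotone and
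integrable. The identity (\ref{tolman}) holds with $G_\sigma$ as well, and
therefore
\begin{equation}\label{CM}
 CM=\int e^\lambda\big(n(\rho)+2G_\sigma(y)\big)\,dx>M+B(\rho)\ge M.
\end{equation}
This shows that $y(\infty)=C>1$.

(b) The minimizer is $\psi_{\max\{y,y_\sigma\}}$. If $y(0)\ge y_\sigma$, then
(\ref{ode}) holds. Otherwise the minimizer equals $\psi_{y_\sigma}(v)$ near the
centre. It is then independent of $x$ there while $\mu'>0$, so that
(\ref{vlasov}) fails.

(c) We have $y'\le cr$ wherever $0\le y\le1$. Hence $y\le(1+y_1)/2$ on a fixed
interval $[0,c^{-1}]$.
\epf

\begin{lemma}\label{order}
Let $\rho_i$ maximize $B$ on $\cR_{M_i}$, $i=1,2$. If $M_1<M_2$, then
$y_1(0)>y_2(0)$.
\end{lemma}
\pf The functions $\min\{m_1,m_2\}$ and $\max\{m_1,m_2\}$ are the mass
functions of some $\rho_-\in\cR_{M_1}$ and $\rho_+\in\cR_{M_2}$. The integrand
of $B$ depends only on $(r,m,m')$, so
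$B(\rho_-)+B(\rho_+)=B(\rho_1)+B(\rho_2)$. Thus $\rho_-$ is a maximizer too.

The case $y_1(0)=y_2(0)$ is excluded by uniqueness. Suppose that
$y_1(0)<y_2(0)$, and let $r_2=\inf\{r:y_2(r)>y_\sigma\}$. As long as both
functions are below $y_\sigma$ they solve the same linear equation. Therefore
$y_1<y_2<1$ on $[0,r_3]$ for some $r_3>r_2$. On this interval $m_2\le m_1$,
and so $\rho_-=\rho_2$. Since $0<\rho_2(r_3)<\sigma$, the pairs $(y,m)$ that
belong to $\rho_-$ and $\rho_2$ agree at $r_3$. Hence they agree everywhere,
which contradicts $M_1<M_2$.
\epf

\begin{lemma}\label{cbe}
Let $\bar\nu=\min\{\nu,3\}$. Every polytrope satisfies
\[ -\D-\M=B(\rho)\le\frac13\int e^\lambda n(\rho)
   \big((3-\bar\nu)\lambda-\bar\nu\lambda^2\big)\,dx. \]
In particular $\D>-\M$ if $k\ge 3/2$.
\end{lemma}
\pf Regard $\zeta=G/n=P/(\varrho+P)$ as a function of $\rho=\varrho(y)$. By
Lemma \ref{eos},
\[ \rho\,\frac{d\zeta}{d\rho}=\zeta(1-\zeta)
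   \Big(\frac{d\ln P}{d\ln\varrho}-1\Big)\le\frac{\zeta}{\bar\nu},
   \qquad\mbox{whereas}\qquad
   \rho\,\frac{d}{d\rho}\ln\frac{\rho}{n}=\zeta. \]
Both $\zeta$ and $\ln(\rho/n)$ tend to zero with $\rho$, so
$\ln(\rho/n)\ge\bar\nu\zeta$. From $1-e^{-t}\le t$ we deduce
\[ B(\rho)=\int e^\lambda n\,\Big(1-e^{-\lambda}\frac{\rho}{n}\Big)dx
   \le\int e^\lambda n\,(\lambda-\bar\nu\zeta)\,dx. \]
Finally (\ref{virial}) gives
$\int e^\lambda n\zeta\,dx=\frac16\int e^\lambda n\,(e^{2\lambda}-1)\,dx
\ge\frac13\int e^\lambda n\,(\lambda+\lambda^2)\,dx$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The mass threshold and existence of minimizers}
\label{ex_sect}

\begin{lemma}\label{usc}
(a) If $\rho\in\cR_{M'}$ and $0<M'<M<M_\sigma$, then
$B_\ast(M)>\frac{M}{M'}B(\rho)$.

\noindent
(b) Let $\rho_i\in\cR_{M_i}$ with $M_i\to M<M_\sigma$, and let $\rho_i\to\rho$
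weak-$\ast$ in $L^\infty$. Then $\int\rho\,dx\le M$ and
$\limsup B(\rho_i)\le B(\rho)$.
\end{lemma}
\pf (a) We use the scaling from \cite{AK}. For $\gamma=M'/M$ the function
$\gamma^2\rho(\gamma\,\cdot)$ lies in $\cR_M$ and has the metric coefficient
$\lambda(\gamma\,\cdot)$. The claim follows from $n(\gamma^2s)>\gamma^2n(s)$
for $s>0$.

(b) We have $m_i\to m$ pointwise, and so $e^{\lambda_i}\to e^\lambda$
boundedly. Since $n$ is concave, the part of $B$ over a ball $\{|x|\le R\}$ is
upper semicontinuous along the sequence. The remaining part of $B(\rho_i)$ is
at most $\int_{|x|\ge R}(e^{\lambda_i}-1)\rho_i\,dx\le c/R$. Let $R\to\infty$.
\epf

\noindent{\bf Proof of Theorem \ref{thmA}\,:} If $B(\rho)>0$, then
$B(t\rho)>0$ for $t<1$ close to $1$. Together with Lemma \ref{usc}(a) this
shows that $\{M:B_\ast(M)>0\}=\,]M_c,M_\sigma[$ for some
$M_c\in[0,M_\sigma]$. By Lemma \ref{red} this is the set on which (CBEC) holds,
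and $B_\ast=0$ elsewhere.

Let $M>M_c$, and let $\rho$ be a weak-$\ast$ limit point of a maximizing
sequence. Then $B(\rho)\ge B_\ast(M)>0$, so $\rho\neq0$. By Lemma
\ref{usc}(a) its mass cannot be less than $M$, and hence $\rho$ is a maximizer.
For $M<M_c$ there is no maximizer, since by Lemma \ref{usc}(a) it would force
$B_\ast>0$ on $]M,M_\sigma[$. The properties of minimizers listed in (a) follow
from Lemma \ref{struct}. If there are two maximizers for some $M$, then their
values $y(0)$ bound a non-empty open interval. By Lemma \ref{order} these
intervals are disjoint for different $M$, so there are at most countably many
of them.

Let $k<3/2$. Then $M_c=0$ by Lemma \ref{red}. Lemma \ref{struct}(c) implies
that maximizers satisfy
\begin{equation}\label{smallM}
 y(0)\to1\quad\mbox{as}\quad M\to0.
\end{equation}
So the supremum $M_s$ of all $M$ that admit a static minimizer is positive.
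Part (b) now follows from Lemmas \ref{struct}(b) and \ref{order}.

Let $k\ge3/2$. Since $B_\ast\ge0$, Lemmas \ref{cbe} and \ref{struct}(b) show
that every maximizer has $y(0)<y_\sigma$ and that no minimizer is static. For
$M\le M_\sigma/2$ we use (\ref{Bsplit}), (\ref{nasy}) with $\nu\ge3$, and the
Hardy-Littlewood-Sobolev inequality to obtain
\[ B(\rho)\le c\int\frac{m}{r}\,\rho\,dx-c^{-1}\int\rho^{4/3}dx
   \le(cM^{2/3}-c^{-1})\int\rho^{4/3}dx. \]
Thus $M_c>0$. If $M_c<M_\sigma$, take maximizers for a sequence
$M_i\downarrow M_c$ and a weak-$\ast$ limit point $\rho$. Then $B(\rho)\ge0$,
and $\rho\ne0$ by Lemma \ref{struct}(c) with $y_1=y_\sigma$. Its mass is at
most $M_c$, so $\rho$ is a maximizer for its own mass. As there are none below
$M_c$, this mass is $M_c$. This completes the proof of (a).

For the homogeneous ball of density $\sigma$,
\[ \frac{B(\rho)}{M}\to\frac{n(\sigma)}{\sigma}\int_0^1
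   \frac{3s^2\,ds}{\sqrt{1-s^2}}-1=\frac{3\pi}{4}\,\frac{n(\sigma)}{\sigma}-1
   \quad\mbox{as}\quad M\to M_\sigma. \]
Hence $M_c<M_\sigma$ if $n(\sigma)/\sigma>\frac{4}{3\pi}$, which is true for
small $\sigma$. If $k\le2$, consider $f=s{\bf 1}_{\{|v|\le1\}}$ with
$\int\E f\,dv=1$. Then $s<1/4$, so $\chi(f)\le f/3$, and
$\int f\,dv\ge1/\sqrt2$. For $\sigma\le 1$ it follows that
$n(\sigma)/\sigma\ge n(1)\ge\sqrt2/3>\frac{4}{3\pi}$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A nonlinear coercivity estimate}
\label{coer_sect}

We fix a polytrope $f_0=a_+^k$, where $a=1-y\E$ and $y=Ce^{\mu_0}$. In this
section $f\ge0$ is any bounded, compactly supported density with $2m/r<1$. Put
$\cH=\D+C\M$ and
\[ d(f)=\iint e^\lambda\Delta,\qquad\Delta=\chi(f)-\chi(f_0)-a(f-f_0). \]
Note that $\Delta\ge\chi(f)-\chi(f_0)-\chi'(f_0)(f-f_0)\ge0$. The expansion of
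$\cH$ about $f_0$ can be written in closed form.

\begin{lemma}\label{ident}
$\displaystyle\cH(f)-\cH(f_0)=d(f)-\int_0^\infty
V\big(\cosh(\lambda-\lambda_0)-1\big)\,dr$.
\end{lemma}
\pf By the definition of $d$,
\[ \D(f)-\D(f_0)=d(f)-\int(e^\lambda-e^{\lambda_0})\,n(\rho_0)\,dx
   -\int_0^\infty ye^\lambda(m-m_0)'\,dr. \]
Let $\Psi=r(e^{-\lambda_0}-e^{-\lambda})$, so that
$\Psi(\infty)=\M(f)-\M(f_0)$. From
$(re^{-\lambda})'=\cosh\lambda-e^\lambda m'$ we get
\[ e^\lambda(m-m_0)'=\Psi'+\cosh\lambda-\cosh\lambda_0
   -(e^\lambda-e^{\lambda_0})m_0'. \]
We insert this and integrate $y\Psi'$ by parts. Then $\cH(f)-\cH(f_0)-d(f)$ is
the integral over $]0,\infty[$ of
\[ y'\Psi-y(\cosh\lambda-\cosh\lambda_0)
   -4\pi r^2G(y)(e^\lambda-e^{\lambda_0}). \]
Here $V=e^{\lambda_0}(y+8\pi r^2G(y))$, and (\ref{ode}) reads
$2ry'=e^{\lambda_0}V-y$. So the last expression equals
$\frac12V(2-e^{\lambda_0-\lambda}-e^{\lambda-\lambda_0})$.
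\epf

Next we record what $d$ controls. For $\phi\in\R$ let
\[ \Theta(\phi)=\frac{(a+\phi)_+^{k+1}-a_+^{k+1}}{k+1}-\phi f_0,\qquad
   \Theta_s=\Theta(s\E)+\Theta(-s\E). \]
The function $\Theta$ is convex, non-negative and zero at $\phi=0$, so
$\Theta(\phi)\le\Theta_s$ if $|\phi|\le s\E$. Young's inequality gives
\begin{equation}\label{young}
 \phi(f-f_0)\le\Delta+\Theta(\phi),\qquad\mbox{and hence}\qquad
 s\E|f-f_0|\le\Delta+\Theta_s.
\end{equation}
For $0<s\le\frac12\min\{y(0),C-1\}$ the function
$\int\Theta_s\,dv=G(y+s)+G(y-s)-2G(y)$ is at most $cs^2$ and vanishes outside a
fixed ball. If we integrate (\ref{young}) and optimize in $s$, we find
\begin{equation}\label{dcontrol}
 \|f-f_0\|\le c\,(d^{1/2}+d),\qquad |m-m_0|\le c\,(r^{3/2}d^{1/2}+d),
 \qquad d=d(f).
\end{equation}
As $s\to0$ we have $s^{-2}\Theta_s\to\E^2\varpi$ a.e., and the integrals tend
to $\int G''(y)\,dx=\iint\E^2\varpi$. By Scheff\'e's lemma,
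\begin{equation}\label{scheffe}
 s^{-2}\Theta_s\to\E^2\varpi\quad\mbox{in}\quad L^1(\R^6).
\end{equation}
For $g\in X$ the Cauchy-Schwarz inequality gives $\|g\|\le c\|g\|_X$ and
$|\lambda_g|\le c\min\{r^{1/2},r^{-1}\}\|g\|_X$. Thus $Q$, $\M$ and all
$\cC'_\Phi$ are continuous on $X$.

The next proof follows the indirect method of Guo and Rein \cite{GR2}. Finitely
many additional Casimir functionals were used in the Newtonian case in
\cite{GL}.

\begin{proposition}\label{coer}
Suppose that (\ref{S}) holds. Then there are an integer $J$ and
$\Phi_1,\dots,\Phi_J\in{\cal F}$ such that
\[ d(f)\le J\Big(|\cH(f)-\cH(f_0)|+|\M(f)-\M(f_0)|^2
   +\sum_{i=1}^J|\cC_{\Phi_i}(f)-\cC_{\Phi_i}(f_0)|^2\Big) \]
whenever $d(f)\le1/J$ and $\|\lambda-\lambda_0\|_\infty\le1/J$.
\end{proposition}
\pf Since $X$ is separable, there is a sequence $(\Phi_i)$ such that the
$\cC'_{\Phi_i}$ are dense in $\{\cC'_\Phi:\Phi\in{\cal F}\}\subset X^\ast$.
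Suppose that for each $J$ the assertion fails for some $f_J$. Put
$\eps_J=d(f_J)^{1/2}>0$ and $g_J=(f_J-f_0)/\eps_J$. Then $\eps_J\to0$. The
difference of the values at $f_J$ and $f_0$ is $o(\eps_J^2)$ for $\cH$, and it
is $o(\eps_J)$ for $\M$ and each $\cC_{\Phi_i}$.

For fixed $\xi>0$ and $s=\xi\eps_J$, (\ref{young}) says that
\[ \E|g_J|\le\xi^{-1}\eps_J^{-2}\Delta_J+\xi s^{-2}\Theta_s. \]
The first term has integral at most $1/\xi$, and the second converges in $L^1$.
As $\xi$ is arbitrary, $(\E g_J)$ is bounded in $L^1$, equi-integrable and
tight. By the Dunford-Pettis theorem, $\E g_J\rightharpoonup\E g$ in $L^1$
along a subsequence. In particular $\M(g)=0$.

Let $\phi$ be a bounded function. We apply (\ref{young}) to $\eps_J\phi$,
multiply by $\eps_J^{-2}e^{\lambda_J}$ and integrate. Since
$\eps_J^{-2}\Theta(\eps_J\phi)\to\frac12\varpi\phi^2$ a.e., with majorants that
converge in $L^1$ by (\ref{scheffe}), we obtain
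\[ \iint e^{\lambda_0}\Big(\phi g-\frac12\,\varpi\phi^2\Big)\le1. \]
Taking the supremum over $\phi$ shows that $g\in X$ and $\|g\|_X^2\le2$.

The weak convergence gives $(\lambda_J-\lambda_0)/\eps_J\to\lambda_g$
pointwise. From $|\lambda_J-\lambda_0|\le\min\{1/J,\,c|m_J-m_0|/r\}$ and
(\ref{dcontrol}) we get
\[ \frac{|\lambda_J-\lambda_0|}{\eps_J}\le c\min\{r^{1/2},r^{-1}\}
   +\min\Big\{\frac{1}{J\eps_J},\frac{c\,\eps_J}{r}\Big\}. \]
The square of the last term has integral $2c/J$ over $]0,\infty[$. Hence the
convergence holds in $L^2(]0,\infty[)$. Lemma \ref{ident}, divided by
$\eps_J^2$, now yields $\int V\lambda_g^2\,dr=2$. Therefore $g\ne0$ and
$Q(g)\le0$.

Finally, $|\Phi_{ss}|\le c\chi''$ implies
$|\Phi(f_J,\ell)-\Phi(f_0,\ell)-\Phi_s(f_0,\ell)(f_J-f_0)|\le c\Delta_J$. Thus
$(\cC_\Phi(f_J)-\cC_\Phi(f_0))/\eps_J\to\cC'_\Phi(g)$ for $\Phi\in{\cal F}$.
This limit vanishes for every $\Phi_i$, and hence for every $\Phi$. We have
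reached a contradiction to (\ref{S}).
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A uniform bound in $v$-space and global existence}
\label{mom_sect}

The essential point of the following proposition is that $c_0$ depends neither
on $A_1$ nor on $T$. Condition (\ref{S}) is not needed here. The use of the
second order field equation to remove pointwise matter terms along a
characteristic originates in the regularity theory of \cite{RRS,A2}.

\begin{proposition}\label{mom}
Let $f_0$ be a polytrope. There is $c_0\ge1$, and for every $A_1\ge 1$ there is
$\delta_1>0$, with the following property. Let $f$ be a regular solution such
that for $t\in[0,T[$
\begin{equation}\label{boot}
 f(t)\le A_1,\qquad\E\le A_1\ \mbox{ on }\ {\rm supp}\,f(t),\qquad
 \|f(t)-f_0\|\le\delta_1.
\end{equation}
Then $\E(t_2)\le c_0\,\E(t_1)$ for $0\le t_1\le t_2<T$ along every
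characteristic.
\end{proposition}
\pf \underline{Step 1: A boosted frame.} Write $\alpha=e^{\mu-\lambda}$. If we
multiply (\ref{vlasov}) by $w$ and integrate in $v$, we get
\[ j_t+2\lambda_tj+\alpha\Big(p_r+\mu_r(\rho+p)+\frac{2p-q}{r}\Big)=0. \]
By (\ref{field}) and $\lambda_r+\mu_r=4\pi re^{2\lambda}(\rho+p)$, this is
equivalent to
\begin{equation}\label{second}
 (\alpha\mu_r)_r-(\lambda_t/\alpha)_t=K:=e^{\lambda+\mu}
 \Big(4\pi(\rho-p+q)-\frac{2m}{r^3}\Big).
\end{equation}
Define
\[ \omega=4\pi\int_r^\infty se^{2\lambda}j\,ds,\qquad F=-\int_r^\infty K\,ds. \]
Then (\ref{field}) and (\ref{second}) give
\begin{equation}\label{omega}
 \omega_r=\lambda_t/\alpha,\qquad\omega_t=\alpha\mu_r-F.
\end{equation}
The same computation applies to $f_0$, because $p_0'=-\mu_0'(\rho_0+p_0)$ and
$q_0=2p_0$. It gives $\omega_0=0$ and $F_0=\alpha_0\mu_0'$.

By continuous dependence it suffices to treat characteristics with $\ell>0$.
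They satisfy
\[ \dot r=\alpha\,\frac{w}{\E},\qquad
   \dot w=-\lambda_tw-\alpha\mu_r\E+\frac{\alpha\ell^2}{r^3\E}. \]
Let $S=\sqrt{1+\ell^2/r^2}$ and define $\theta$ by $w=S\sinh\theta$, so that
$\E=S\cosh\theta$. With $L=\alpha(1-S^{-2})/r\ge0$ we find
\[ \dot r=\alpha\tanh\theta,\qquad\dot S=-SL\tanh\theta,\qquad
   \dot\theta=-\lambda_t\tanh\theta-\alpha\mu_r+L. \]
By (\ref{omega}), the shifted rapidity $\vartheta=\theta+\omega(t,r)$ and
$U=\tanh\vartheta$ obey
\begin{equation}\label{Udot}
 \dot\vartheta=L-F,\qquad\dot U=(1-U^2)(L-F).
\end{equation}
No pointwise matter terms are left in these equations.

\underline{Step 2: The coefficients are close to the static ones.} In this step
$c$ may depend on $A_1$. Let $h=|\rho-\rho_0|+|p-p_0|+|q-q_0|+|j|$. By
(\ref{boot}) we have $h\le c$, $\int h\,dx\le4\delta_1$ and
$|m-m_0|\le\min\{cr^3,\delta_1\}$. Splitting the integrals at
$s=\delta_1^{1/3}$, we obtain
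\begin{gather*}
 \sup_r\frac{|m-m_0|}{r}+\int_0^\infty\Big(sh+\frac{|m-m_0|}{s^2}\Big)ds
 \le c\,\delta_1^{2/3},\\
 \int_r^\infty\Big(h+\frac{|m-m_0|}{s^3}\Big)ds
 \le c\min\{\delta_1^{1/3},\delta_1r^{-2}\}.
\end{gather*}
Also $|K_0|\le c(1+r)^{-3}$. Hence for any given $\eps\in\,]0,1]$ we can choose
$\delta_1=\delta_1(A_1,\eps)$ so small that
\begin{equation}\label{close}
 |\lambda-\lambda_0|+|\mu-\mu_0|+|\omega|+(1+r)^2|F-F_0|\le\eps.
\end{equation}
From now on only (\ref{close}) is used, and all constants depend on $f_0$
alone. In particular,
\begin{equation}\label{basic}
 c^{-1}\le\alpha\le c,\qquad|F|\le\frac{c}{(1+r)^2},\qquad
 |U-\tanh\theta|\le c\,\eps\,(1-U^2).
\end{equation}

\underline{Step 3: Fast particles escape.} Let $Y=re^{-\mu_0(r)}U$. We use
(\ref{Udot}), then $U=\tanh\theta+{\cal O}(\eps)$ and
$rF=\alpha r\mu_0'+{\cal O}(\eps)$, to get
\begin{align*}
 e^{\mu_0}\dot Y&=(1-r\mu_0')\,\alpha U\tanh\theta
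 +(1-U^2)\big(\alpha(1-S^{-2})-rF\big)\\
 &=\alpha\,(1-r\mu_0'-\E^{-2})+{\cal O}(\eps).
\end{align*}
By Lemma \ref{photon}, $\sup r\mu_0'<1$. So we can fix $\eps>0$ and
$\E_1\ge 1$, depending only on $f_0$, such that $\dot Y\ge c^{-1}$ whenever
$\E\ge\E_1$. Let ${\cal I}$ be any time interval on which $\E\ge\E_1$. Since
$|Y|\le cr$,
\[ \int_{\cal I}|F|\,dt\le c\int_{\cal I}\frac{dt}{(1+r)^2}
   \le c\int_{\R}\frac{dY}{(1+|Y|)^2}\le c. \]
As $|U|<1$, the second equation in (\ref{Udot}) then gives
$\int_{\cal I}(1-U^2)L\,dt\le c$.

\underline{Step 4: The energy gain is bounded.} The function
$H=\ln(S\cosh\vartheta)$ satisfies $|H-\ln\E|\le|\omega|\le1$ and
\[ \dot H=(U-\tanh\theta)L-UF. \]
By (\ref{basic}) and Step 3, $\int_{\cal I}|\dot H|\,dt\le c$. So $\E$ changes
by at most a fixed factor on ${\cal I}$. If $\E(t_2)>\E_1$, we take for
${\cal I}$ the largest such interval in $[t_1,t_2]$ that ends at $t_2$. In all
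cases $\E(t_2)\le c\max\{\E(t_1),\E_1\}\le c\,\E_1\E(t_1)$.
\epf

\noindent{\bf Proof of Theorem \ref{thmC}\,:} Given $A$, put $A_1=2c_0A$.
Constants may now depend on $A$. A density that satisfies (\ref{boot}) has
$d(f)\le c\|f-f_0\|$, and $\|\lambda-\lambda_0\|_\infty\le c\delta_1^{2/3}$ by
Step 2. We fix $\delta_1$ so small that Propositions \ref{coer} and \ref{mom}
both apply under (\ref{boot}).

Let $\delta=\|\mathring f-f_0\|<\delta_1$. At $t=0$ we have
$|\lambda-\lambda_0|\le c\min\{r^2,\delta/r\}$. Hence the values of $\M$,
$\cC_{\Phi_i}$ and, by Lemma \ref{ident}, of $\cH$ at $\mathring f$ and at
$f_0$ differ by at most $c\delta$. These quantities are conserved, and
$f(t)\le A$. As long as (\ref{boot}) holds, Proposition \ref{coer},
(\ref{dcontrol}) and Proposition \ref{mom} therefore yield
\[ \|f(t)-f_0\|\le C_A\delta^{1/2},\qquad
   \E\le c_0A=A_1/2\ \mbox{ on }\ {\rm supp}\,f(t). \]
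If $C_A\delta^{1/2}\le\delta_1/2$, this improves (\ref{boot}). By continuity in
$t$ both bounds hold on the maximal interval of existence, which is
$[0,\infty[$ by the continuation criterion of \cite{RR}.

Timelike geodesics are characteristics, and for an affine parameter $\tau$ the
derivative $dt/d\tau$ is a constant multiple of $e^{-\mu}\E$. Since $\mu$ is
bounded, Proposition \ref{mom} shows that towards the future $dt/d\tau$ is at
most $c$ times its initial value, with one $c$ for all timelike geodesics. By
continuous dependence the same is true for null geodesics. Thus on bounded
parameter intervals a causal geodesic remains in a compact subset of the
tangent bundle, and so it is future complete.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Which polytropes are stable?}
\label{which_sect}

Condition (\ref{S}) follows from
\begin{equation}\label{S0}
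 Q>0\ \mbox{ on }\ Z\setminus\{0\},\qquad
 Z=\{g\in X:\ \M(g)=\cN'(g)=0\}.
\end{equation}
The link between (\ref{S0}) and the binding energy is Ipser's criterion
\cite{Ip}, of which \cite{LW} gives a rigorous and much more extensive account.
We include a short proof of what we need. It takes the initial positivity from
Theorem \ref{thmA} and continues it in both $k$ and $\kappa$.

Let $f_0=f_\kappa$ be a polytrope with mass $M$ and particle number $N$. Let
$Q(\cdot,\cdot)$ be the bilinear form of $Q$, and put
$Z^Q=\{g\in X:Q(g,h)=0\mbox{ for all }h\in Z\}$.

\begin{lemma}\label{kernel}
The space $Z^Q$ is spanned by $g_1=\partial_\kappa f_\kappa$ and
$g_2=\partial_\gamma\big(\gamma^2f_\kappa(\gamma x,v)\big)|_{\gamma=1}$. If
$b'(\kappa)\ne0$, then $Z\cap Z^Q=\{0\}$.
\end{lemma}
\pf We have $g\in Z^Q$ if and only if $Q(g,\cdot)=c_1\M+c_2\cN'$ for some
$c_1,c_2\in\R$. Let $N_0(r)=\int f_0\,dv$. By Fubini's theorem the last
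identity means that
\begin{equation}\label{EL}
 g=\varpi\,(c_2-\eta(r)\E),\qquad
 -e^{\lambda_0}\eta=c_1+\int_r^\infty\Big(\frac{e^{2\lambda_0}V\lambda_g}{s}
 +4\pi c_2\,s\,e^{3\lambda_0}N_0\Big)ds.
\end{equation}
So $Z^Q$ consists of those $g=\varpi(c_2-\eta\E)$ for which
$\eta\in C([0,\infty[)$ solves
\begin{equation}\label{lin}
 \eta'+\lambda_0'\eta=\frac{e^{\lambda_0}V\lambda_g}{r}
 +4\pi c_2\,r\,e^{2\lambda_0}N_0.
\end{equation}
Here $|\lambda_g(r)|\le cr^2(|c_2|+\max_{[0,r]}|\eta|)$. By Gronwall's lemma
$g$ is determined by $(c_2,\eta(0))$.

Now write $\gamma^2f_\kappa(\gamma x,v)=(\tau-\tilde y\E)_+^k$ with
$\tau=\gamma^{2/k}$ and $\tilde y=\tau y(\gamma\,\cdot)$. By (\ref{ode}), this
density and its metric coefficient $\tilde\lambda$ satisfy
\[ 2r\tilde y'=e^{2\tilde\lambda}\Big(\tilde y+\frac{8\pi r^2}{k+1}
   \int(\tau-\tilde y\E)_+^{k+1}dv\Big)-\tilde y. \]
We differentiate with respect to $\kappa$ or $\gamma$ at $\gamma=1$ and use
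$2r\lambda_0'=e^{2\lambda_0}(8\pi r^2\rho_0-1)+1$. The result is (\ref{lin}),
where $c_2$ and $\eta$ are the derivatives of $\tau$ and $\tilde y$. The two
vectors $(c_2,\eta(0))$ so obtained are $(0,-1)$ and $\frac2k(1,y(0))$. They
are independent, which proves the first claim. Finally $(\M,\cN')$ maps $g_1$
to $(\partial_\kappa M,\partial_\kappa N)$ and $g_2$ to $-(M,N)$. These vectors
are independent if $b'(\kappa)\neq0$.
\epf

\noindent{\bf Proof of Theorem \ref{thmB}(a)\,:} By Lemma \ref{struct} a static
minimizer $f_0$ is a polytrope, and $\rho_0(r)<\sigma$ for $r>0$. Let $g\in X$
be bounded with $\M(g)=0$, and suppose that $g$ vanishes outside
$\{f_0\ge\eps,\,r\ge\eps\}$ for some $\eps>0$. Then $f_0+tg\in{\cal A}$ for
small $|t|$, and Lemma \ref{ident} gives
\[ 0\le\cH(f_0+tg)-\cH(f_0)=\frac{t^2}{2}\,Q(g)+o(t^2). \]
Such $g$ are dense in $\ker\M\subset X$, so $Q\ge0$ on $\ker\M$.

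Suppose that $g\in Z$ and $Q(g)=0$. By the Cauchy-Schwarz inequality for $Q$ on
$\ker\M$ we have $Q(g,\cdot)=c_1\M$. Since $g_2\in Z^Q$, it follows that
$0=Q(g,g_2)=-c_1M$. Thus (\ref{EL}) holds with $c_1=c_2=0$. As $\M(g)=0$, both
$m_g$ and $\eta$ vanish outside the support of $\rho_0$. Equation (\ref{lin})
and $m_g'=-4\pi r^2G''(y)\eta$ form a homogeneous linear system for
$(\eta,m_g)$ on $]0,\infty[$, and hence $g=0$. This proves (\ref{S0}), and
Theorem \ref{thmC} applies.
\epf

\begin{lemma}\label{newton}
On every compact set of exponents $k\in\,]0,7/2[$, the number $\kappa_b$ has a
positive lower bound.
\end{lemma}
\pf Substitute $r=\kappa^{(1-\nu)/2}s$, $y=1-\kappa\hat y(s)$ and
$m=\kappa^{(3-\nu)/2}\hat m(s)$. By (\ref{Gam}), the system (\ref{ode}) becomes
\[ \hat y'=-\frac{y\hat m/s^2+4\pi\kappa s\,\hat y_+^{\nu+1}\Gamma(y)}
   {1-2\kappa\hat m/s},\qquad
   \hat m'=4\pi s^2\hat y_+^\nu\big((\nu+1)\Gamma(y)-\kappa\hat y\Gamma'(y)\big), \]
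with $\hat y(0)=1$. The right-hand sides are $C^1$ in the unknowns and in
$(k,\kappa)$, including $\kappa=0$. At $\kappa=0$ this is the Lane-Emden
equation of index $\nu<5$. Its solution has a simple first zero $\hat R$. With
$\hat M=\hat m(\hat R)$, the integral of its pressure
$\Gamma(1)\hat y_+^{\nu+1}$ over $\R^3$ equals $\hat M^2/((5-\nu)\hat R)$, by
the virial theorem and the Betti-Ritter formula \cite[Ch.~IV]{Ch}. Hence
$f_\kappa$ is a polytrope for small $\kappa$, locally uniformly in $k$, and the
rescaled radius $\hat R$ and mass $\hat M$ are $C^1$ in $(k,\kappa)$ up to
$\kappa=0$.

We have $N=\int e^\lambda(n+kG)\,dx$, and $CM=\int e^\lambda(n+2G)\,dx$ by
(\ref{tolman}). Therefore
\[ \frac NM=\Big(1-\frac{2\kappa\hat M}{\hat R}\Big)^{-1/2}
   +\frac{(k-2)\kappa}{\hat M}\int_0^{\hat R}4\pi s^2e^\lambda\,
   \hat y^{\nu+1}\Gamma(y)\,ds. \]
This function is $C^1$ up to $\kappa=0$, where its $\kappa$-derivative equals
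\[ \frac{\hat M}{\hat R}\Big(1+\frac{k-2}{5-\nu}\Big)
   =\frac{3}{7-2k}\,\frac{\hat M}{\hat R}>0. \]
The claim follows by compactness.
\epf

\noindent{\bf Proof of Theorem \ref{thmB}(b)\,:} For a polytrope put
\[ \Lambda(k,\kappa)=\sup\Big\{\int_0^\infty V\lambda_g^2\,dr:\
   g\in Z,\ \|g\|_X\le1\Big\}. \]
We claim that the supremum is attained and continuous in $(k,\kappa)$. Write
$g=\phi h$, where $\phi=(e^{-\lambda_0}\varpi)^{1/2}$ and $h$ lies in the fixed
space of spherically symmetric functions in $L^2(\R^6)$. Along a convergent
sequence of parameters $\varpi$ converges a.e., the supports stay bounded, and
$\iint\E^2\varpi=\int G''(y)\,dx$ converges. So $\phi$ is continuous in $L^2$
by Scheff\'e's lemma. The operator ${\cal T}:h\mapsto V^{1/2}\lambda_{\phi h}$
has the kernel $V(r)^{1/2}e^{2\lambda_0(r)}r^{-1}{\bf 1}_{\{|x|\le r\}}\E\phi$.
The square of its $L^2(\R^6)$-norm is at most $c\min\{r,r^{-2}\}$, locally
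uniformly in the parameters. Thus ${\cal T}$ is a Hilbert-Schmidt operator into
$L^2(]0,\infty[)$ and depends continuously on $(k,\kappa)$. The condition
$g\in Z$ says that $h$ is orthogonal to
\[ \E\phi\qquad\mbox{and}\qquad
   \Big(e^{\lambda_0}+4\pi\E\int_r^\infty se^{3\lambda_0}N_0\,ds\Big)\phi. \]
These vectors are linearly independent and continuous in the parameters. If
$\Pi$ is the projection onto their orthogonal complement, then
$\Lambda=\|{\cal T}\Pi\|^2$ in the operator norm, and the claim follows.

Hence (\ref{S0}) is equivalent to $\Lambda<1$. If $\Lambda=1$, then $Q\ge0$ on
$Z$ and $Q(g)=0$ for some $g\in Z\setminus\{0\}$. This $g$ lies in $Z\cap Z^Q$.
By Lemma \ref{kernel} we conclude that $\Lambda\ne1$ wherever $b'>0$. By Lemma
\ref{newton} the set $\{(k,\kappa):0<k<7/2,\ 0<\kappa<\kappa_b(k)\}$ is path
connected. By Theorem \ref{thmA}(b) and (\ref{smallM}), with $k=\sigma=1$ and
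$M$ small, it contains the parameters of a static minimizer. There $\Lambda<1$
by the proof of part (a). So $\Lambda<1$ on the whole set, and Theorem
\ref{thmC} applies.
\epf

\noindent{\bf Proof of Theorem \ref{thmB}(c)\,:} By Lemma \ref{cbe} we may
assume that $k\in[1,3/2[$. Fix $\kappa_0\in\,]0,1[$ below $\kappa_b$ for all
these $k$. By part (b) it suffices to show that polytropes with
$\kappa\ge\kappa_0$ have $B(\rho)<0$ if $k$ is close to $3/2$. All constants
below are independent of $k$ and $\kappa$.

First we bound the mass. For $r\le R/2$, integration of $y'/y\ge m/r^2$ over
$[r,R]$ gives $-\ln y\ge m/(2r)$, and so $1-y\ge m/(4r)$. By convexity and
(\ref{Gam}), $\varrho(y)\ge G(y)/(1-y)\ge c^{-1}(1-y)^3$. Thus
$m'\ge c^{-1}m^3/r$ on $[R/4,R/2]$, which forces $m(R/4)\le c$. Since $m/r^3$
is non-increasing, $M\le c$.

Next let $y(r_1)=1-\kappa_0/2$. We show that $r_1\ge c^{-1}$, using the
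notation of Lemma \ref{photon}. The substitution $s=y\E$ shows that
$y^4\varrho$ is decreasing and that $-y^5\varrho'\le4\pi$. So $\Xi\le c$ on
$[0,r_1]$. Also $z<3/10$ and $r\mu'\le5z$. On any interval in $]0,r_1]$ on
which $u\le1/2$, (\ref{zu}) gives $rz'\le-z/2$, whence $\int z\,dr/r\le1$, and
it gives $ru'/u\ge-cz$. Since $u(0)=3$, it follows that $u\ge c^{-1}$ on
$[0,r_1]$. Therefore $y'\le5z/r=20\pi r\rho/u\le cr$ while $y$ passes from
$1-\kappa_0$ to $1-\kappa_0/2$, and so $r_1\ge c^{-1}$.

Thus $\rho\ge c^{-1}$ on $[0,c^{-1}]$, while $M$ and $\lambda$ are bounded.
Lemma \ref{cbe} now yields $B(\rho)\le c\,(3-\nu)-c^{-1}$, which is negative
for $k$ close to $3/2$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Two technical lemmas}
\label{tech_sect}

\subsection{The equation of state}

\begin{lemma}\label{eos}
For $k>0$ and $y\in\,]0,1[$,
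\[ \Xi:=-\frac{y\varrho'}{\varrho}\ge3+\frac{\varrho}{3P},\qquad
   \frac{d\ln P}{d\ln\varrho}\le\max\Big\{1+\frac1\nu,\frac43\Big\}. \]
\end{lemma}
\pf Let $\langle h\rangle=ky\int_{y\E<1}h\,(1-y\E)^{k-1}dv$. Then
$\langle\E^2\rangle=-y\varrho'$, and integration by parts gives
$\langle h|v|^2/\E\rangle=\int{\rm div}_v(hv)\,\psi_y\,dv$. The choice
$h=\E^3/|v|^2$ and the Cauchy-Schwarz inequality yield
\[ -y\varrho'=3\varrho+\int\frac{\E^3}{|v|^2}\,\psi_y\,dv
   \ge3\varrho+\frac{\varrho^2}{3P}. \]
For the second estimate let $\phi=(1-y\E)/y+|v|^2/(2\E)$. With $h=\E$ and
$h=|v|^2/\E$ we find
\[ \langle\E\phi\rangle=\nu\varrho+\frac32P,\qquad
   \langle\phi^2\rangle\le\Big(k(k+1)+3k+\frac{15}{4}\Big)P=\nu(\nu+1)P. \]
Hence $-y\varrho'\ge\langle\E\phi\rangle^2/\langle\phi^2\rangle
\ge\varrho(\nu\varrho+3P)/((\nu+1)P)$, and
\[ \frac{d\ln P}{d\ln\varrho}=\frac{\varrho(\varrho+P)}{-y\varrho'P}
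   \le\frac{(\nu+1)(\varrho+P)}{\nu\varrho+3P}. \]
The right-hand side is monotone in $P/\varrho\in[0,\frac13]$, and its values at
the endpoints are $1+\frac1\nu$ and $\frac43$.
\epf

\subsection{Absence of photon spheres}

\begin{lemma}\label{photon}
Every polytrope satisfies $2m/r<3/5$ and $\sup_{r>0}r\mu'(r)<1$.
\end{lemma}
\pf Put $z=m/r$ and $u=4\pi r^3\rho/m$. Let $\xi=p/\rho\in\,]0,\frac13]$ where
$\rho>0$, and $\xi=0$ elsewhere. Since $\rho$ is non-increasing we have
$u\le3$, and $(z,u)\to(0,3)$ as $r\to0$. Furthermore,
\begin{equation}\label{zu}
 rz'=z(u-1),\qquad r\mu'=\frac{z(1+\xi u)}{1-2z},\qquad
 ru'=u(3-u-\Xi\,r\mu'),
\end{equation}
the last equation being valid where $\rho>0$. If $1\le u\le3$, then Lemma
\ref{eos} gives
\[ \Xi\,(1+\xi u)\ge\Big(3+\frac{1}{3\xi}\Big)(1+\xi u)
   \ge3+\frac u3+2\sqrt u\ge\frac{13}{3}+u. \]
Let $\bar u=\max\{u,1\}$. We claim that $\bar u+10z<4$ for all $r$. This is
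true near $r=0$. Suppose that there is a first point of equality. If $u<1$
there, then $z'<0$, which is impossible. If $u\ge1$, then $u+10z$ reaches the
value $4$ for the first time at this point. But $z=(4-u)/10$ leads to
\begin{align*}
 r(u+10z)'&\le u(3-u)+(4-u)(u-1)-\frac{u(4-u)(13+3u)}{6(1+u)}\\
 &=-\frac{(3u-7)^2(2u+1)+u^2-1}{12(1+u)}<0,
\end{align*}
which is again impossible. So the claim holds, and in particular $z<3/10$.
Moreover,
\[ z(3+\xi u)<\frac{(4-\bar u)(9+\bar u)}{30}\le1, \]
which by (\ref{zu}) means that $r\mu'<1$. Since $r\mu'$ tends to zero as
$r\to0$ and as $r\to\infty$, its supremum is less than $1$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
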